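\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{booktabs}
\usepackage{float}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Qbar}{\overline{\Q}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Rational points on modular curves $X_0^+(N)$ for composite $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}
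\keywords{Modular curves, $\Q$-curves, isogenies, rational points}

\begin{document}

\begin{abstract}
We determine all composite $N$ for which the modular curve $X_0^+(N)$ has a rational point that is neither a cusp nor a CM point. Apart from the levels of genus $0$, they are
$$N\in\{65,91,125\}.$$
The main step is to remove the hypothesis on Mordell--Weil ranks from a theorem of Momose. We do this by comparing the norms of the $j$-invariants of two isogenous $\Q$-curves, both at infinity and at a prime dividing $N$.
\end{abstract}

\maketitle

\section{Introduction}

One of the basic questions about elliptic curves is which degrees their isogenies can have. Over $\Q$ it was answered by Mazur \cite{Mazur78} and Kenku \cite{Kenku}, who found the rational points on all the curves $X_0(N)$. Over quadratic fields, the first new phenomenon is that an elliptic curve can be isogenous to its Galois conjugate. Such a curve is a quadratic \emph{$\Q$-curve}, and if the isogeny is cyclic of degree $N$, it gives a rational point on $X_0^+(N)=X_0(N)/w_N$.

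These quotients are much less well understood than the curves $X_0(N)$. They have rational points with complex multiplication (CM) for infinitely many $N$, so one cannot hope to show that all their rational points are cusps. A rational point on $X_0^+(N)$ is called \emph{exceptional} if it is neither a cusp nor a CM point.

\begin{conjecture}[Elkies \cite{Elkies}]\label{conj:elkies}
There are only finitely many $N$ such that $X_0^+(N)$ has an exceptional point.
\end{conjecture}

For composite $N$, the main general result is due to Momose \cite{Momose}. He proved that there are no exceptional points if $N$ has a prime factor $p\geq 11$, $p\neq 13,37$, such that the abelian variety $J_0^-(p)=J_0(p)/(1+w_p)J_0(p)$ has rank $0$ over $\Q$. This hypothesis has to be checked one prime at a time, and it is sometimes false, for example for $p=389$. Arai and Momose \cite{AraiMomose} later dealt with the multiples of $37$. Bilu and Parent \cite{BiluParent} brought in Runge's method and isogeny estimates from transcendence theory, and together with Rebolledo \cite{BPR} they solved the cases $N=p^r$, for $r>1$ and $p\geq 11$, $p\neq 13$.

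In low genus, Galbraith \cite{Galbraith} discovered exceptional points for the composite levels $91$ and $125$. Quadratic Chabauty has since been used to find all the rational points for $N=169$ \cite{BDMTV}, $N=91$ \cite{BBBM} and $N=125$ \cite{ArulMuller}, which completed the composite levels of genus $2$ to $6$. For the quotients by the full Atkin--Lehner group, Hashimoto, Keller and Le Fourn \cite{HKL} proved an integrality result for the $j$-invariants in non-squarefree level.

In this paper we settle all composite levels. Let
\begin{align*}
\cE={}&\{4,6,8,9,10,12,14,15,16,18,20,21,24,25,26,27,32,35,36,39,49,50\}\\
&\cup\{65,91,125\}.
\end{align*}
The first line lists the composite $N$ for which $X_0^+(N)$ has genus $0$.

\begin{theorem}\label{thm:main}
Let $N$ be composite. Then $X_0^+(N)$ has an exceptional point if and only if $N\in\cE$.
\end{theorem}

In other words, the composite degrees of non-CM quadratic $\Q$-curves are exactly the elements of $\cE$. What is left of Conjecture \ref{conj:elkies} is the case of prime $N$, to which our method does not apply. Most of the work goes into the following unconditional form of Momose's theorem.

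\begin{theorem}\label{thm:large}
Let $N$ be a composite integer with a prime factor $p=11$ or $p\geq 17$. Then $X_0^+(N)$ has no exceptional points.
\end{theorem}

We sketch the proof in the hardest case, where $N=pM$ with $p$ large and the $\Q$-curve $E$ is defined over an imaginary quadratic field. Let $E'$ be the curve reached from $E$ by the $p$-part of the $N$-isogeny. We first show that $j(E)$ is integral. It follows that the discriminant modular form has the same Petersson norm at $E$ and $E'$, and from this the maximum principle gives
$$0<\Bigl|\,|j(E)|^{2/3}-|j(E')|^{2/3}\Bigr|<144.$$
On the other hand, we show that the cube of this difference is an integer divisible by $p^3$. Hence $p<144$, and all such primes were already covered by Momose and Arai--Momose. This argument needs neither isogeny estimates nor a computer, although some of the results that we quote for prime powers and for small levels do.

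The notation is fixed in Section \ref{sec:notation}. In Section \ref{sec:method} we develop the tools, and in Section \ref{sec:results} we go through the cases and prove the two theorems. Section \ref{sec:tables} contains the tables.

\section{Conventions and notation}\label{sec:notation}

We view $\Qbar$ as a subfield of $\CC$. The letter $K$ always denotes a quadratic field, $\sigma$ its non-trivial automorphism and $\Nm$ the norm from $K$ to $\Q$. A \emph{Hall divisor} of $N$ is a divisor $a$ with $\gcd(a,N/a)=1$. A point $\tau$ of the upper half-plane $\HH$ represents the point $(\CC/(\Z+\tau\Z),\langle 1/N\rangle)$ of $X_0(N)$. We write $q=e^{2\pi i\tau}$ and $\Delta=\eta^{24}=q\prod(1-q^n)^{24}$.

An \emph{exceptional lift of level $N$} is a non-cuspidal non-CM point $x\in X_0(N)(K)$, for some $K$, such that $x^\sigma=w_N(x)$. Its image on $X_0^+(N)$ is an exceptional point. By \cite{Mazur78,Kenku}, the curve $X_0(N)$ has no non-cuspidal rational points for composite $N\notin\cE$. So for such $N$ every exceptional point comes from an exceptional lift.

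Let $x$ be an exceptional lift of level $N$, represented by a pair $(E,C)$ defined over $K$. For $a\mid b\mid N$ we put
$$E_a=E/C[a],\qquad j_a=j(E_a)\in K,$$
and we let $\varphi_{a,b}\colon E_a\to E_b$ be the natural isogeny. The equality $x^\sigma=w_N(x)$ implies that
\begin{equation}\label{eq:conj}
j_a^\sigma=j_{N/a},\qquad \varphi_{a,b}^\sigma\simeq\widehat\varphi_{N/b,N/a},
\end{equation}
where the hat denotes the dual isogeny and $\simeq$ is isomorphism over $\Qbar$. A cyclic isogeny between two given non-CM curves is unique up to sign. Therefore the $j_a$, for $a\mid N$, are pairwise distinct. None of them is $0$ or $1728$. We call $x$ \emph{integral} if $j_1$ is an algebraic integer. In that case all the $E_a$ have potentially good reduction everywhere.

Finally, we define a continuous function $h\colon\CC\to\R$ by
$$h(j(\tau))=-\log\bigl((\im\tau)^6|\Delta(\tau)|\bigr).$$
It is smooth outside $\{0,1728\}$ and satisfies $h(\bar z)=h(z)$. Up to normalization, it is the archimedean part of the Faltings height; see \cite{BMR} for a detailed study.

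\section{The comparison method}\label{sec:method}

\subsection{Lowering the level}
We begin with two ways of passing to a smaller level. The first one lets us use descriptions of the quadratic points on $X_0(n)$ for $n\mid N$, as in the going-down method of \cite{NajmanVukorepa,AKMNOV,NajmanNovak}.

\begin{lemma}\label{lem:down}
Let $x$ be an exceptional lift of level $N$.
\begin{itemize}
\item[(a)] If $n$ is a proper divisor of $N$, then the image $y=(E,C[n])$ of $x$ is a non-CM quadratic point on $X_0(n)$ with $y^\sigma\neq w_n(y)$.
\item[(b)] If $k^2$ is a proper divisor of $N$, then there is an exceptional lift of level $N/k^2$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $j(y^\sigma)=j_N$, which differs from $j(y)=j_1$ and from $j(w_n(y))=j_n$. This proves (a). For (b), take the point given by $\varphi_{k,N/k}$ and use \eqref{eq:conj}.
\end{proof}

We will use the following known cases. Parts (a) and (b) are also recalled in \cite[Theorems 2.1 and 2.2]{ArulMuller}.

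\begin{theorem}\label{thm:known}
Let $N\notin\cE$ be composite. Then $X_0^+(N)$ has no exceptional points in each of the following cases.
\begin{itemize}
\item[(a)] $N$ has a prime factor $p$ with $p=11$ or $17\leq p\leq 149$ \textup{(\cite[Theorem 0.1]{Momose}, and \cite[Theorem 1.2]{AraiMomose} for $p=37$)}.
\item[(b)] $N$ is divisible by $26$, $27$, $35$, $98$ or $343$ \textup{(\cite[Proposition 2.11]{Momose})}.
\item[(c)] $N$ is a power of a prime $p\geq 17$ \textup{(\cite[Theorem 1.1]{BPR})}.
\item[(d)] The genus of $X_0^+(N)$ is between $2$ and $6$ \textup{(\cite[Theorem 1.3]{ArulMuller})}.
\end{itemize}
\end{theorem}

\subsection{Integrality}
The next step is a version of the formal immersion argument of Mazur \cite{Mazur78} and Kamienny \cite{Kamienny}. We need it at every prime, including $2$. For this we use a computation with modular symbols of the kind introduced by Merel \cite{Merel}.

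\begin{lemma}\label{lem:symbol}
Let $p\geq 151$ be prime, let $H=H_1(X_0(p)(\CC),\Z)$, and let $\xi\in H$ be the modular symbol $\{0,1/2\}$. Then $(1+T_2)\xi\notin 2H$.
\end{lemma}

\begin{proof}
Since $\{0,1\}=0$, we have
$$(1+T_2)\xi=\{0,\tfrac12\}+\{0,1\}+\{0,\tfrac14\}+\{\tfrac12,\tfrac34\}=\{0,\tfrac14\}+\{0,-\tfrac14\}.$$
For $t\in\PP^1(\F_p)$ put $St=-1/t$ and $Ut=St-1$. By Manin's theorem \cite{Manin}, the homology of $X_0(p)$ relative to the cusps is generated by symbols $[t]$, with defining relations
$$[t]+[St]=0,\qquad [t]+[Ut]+[U^2t]=0,\qquad [t]=0\ \text{ if $St=t$ or $Ut=t$}.$$
Here $[k]=\{0,1/k\}$ for $k\in\Z$. So it is enough to find a function $\lambda\colon\PP^1(\F_p)\to\F_2$ which satisfies these relations and has $\lambda(4)+\lambda(-4)=1$.

There are integers $a,a^*$ with $aa^*\equiv-1\pmod p$ and
\begin{equation}\label{eq:chord}
4<a\leq\frac{p-5}{4},\qquad \frac p4<a^*\leq\frac{3p-5}{4}.
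\end{equation}
Indeed, we can take the following, with $r$ chosen so that $a^*$ is an integer:
$$\begin{array}{llll}
p\equiv\pm3\pmod 8: & a=8, & a^*=(rp-1)/8, & r\in\{3,5\},\\
p\equiv\pm7\pmod{16}: & a=16, & a^*=(rp-1)/16, & r\in\{7,9\},\\
p\equiv\pm1\pmod{16}: & a=3(p\mp1)/16, & a^*=(rp\pm16)/3, & r\in\{1,2\}.
\end{array}$$
Let $\chi\colon\PP^1(\F_p)\to\F_2$ be the indicator function of $\{a,a+1,\dots,a^*-1\}$, and put $\lambda(t)=\chi(t)+\chi(Ut)$. Since $U^3=1$, the relations involving $U$ hold. The function $\delta(t)=\chi(t)+\chi(t-1)$ is the indicator function of $\{a,a^*\}$, and $S$ interchanges $a$ and $a^*$. Hence $\lambda(t)+\lambda(St)=\delta(t)+\delta(St)=0$, and $\lambda(t)=\delta(t)=0$ if $St=t$. Finally,
$$\lambda(4)+\lambda(-4)=\chi(4)+\chi(-4)+\chi(-5/4)+\chi(-3/4).$$
The first two terms vanish. One of the residues $-5/4$ and $-3/4$ is represented by $(p-5)/4$ or $(p-3)/4$, and the other one by $(3p-5)/4$ or $(3p-3)/4$. By \eqref{eq:chord}, the sum is $1$.
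\end{proof}

\begin{proposition}\label{prop:integral}
Suppose that $N$ is composite, is not a square, and has a prime factor $p\geq151$. Then every exceptional lift $x$ of level $N$ is integral.
\end{proposition}

\begin{proof}
Suppose that $v(j_1)<0$ for a valuation $v$ of $K$ above a prime $\ell$, normalized by $v(\ell)=1$. Over $\overline{K}_v$ the curve $E$ is a Tate curve. If $d$ is the order of $C\cap\mu_N$, then $v(j_N)=(d^2/N)\,v(j_1)$. As $N$ is not a square, we get
\begin{equation}\label{eq:unequal}
v(j_N)<0,\qquad v(j_N)\neq v(j_1).
\end{equation}
Since $j_N=j_1^\sigma$, the prime $\ell$ splits in $K$, and $K_v=\Q_\ell$.

For non-zero $t\in\ell\Z_\ell$, let $z(t)=(\mathbb{G}_m/t^{\Z},\mu_p)\in X_0(p)(\Q_\ell)$. Every non-cuspidal point of $X_0(p)(\Q_\ell)$ with non-integral $j$-invariant is of the form $z(t)$ or $w_p(z(t))$. So if $y$ is the image of $x$ on $X_0(p)$, we can write
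$$y=w_p^{e_1}(z(t_1)),\qquad y^\sigma=w_p^{e_2}(z(t_2)),\qquad e_1,e_2\in\{0,1\}.$$
Put $s=(-1)^{e_1+e_2}$. If $s=1$, then $v(t_1)/v(t_2)=v(j_1)/v(j_N)\neq1$ by \eqref{eq:unequal}. If $s=-1$, then $t_1\neq t_2$ by Lemma \ref{lem:down}(a). In both cases the numbers
$$b_n=\frac{t_1^n+st_2^n}{n(t_1+st_2)}\in\Q_\ell$$
are defined and satisfy $v(b_n)\geq n-1-v(n)$. Thus $b_1=1$, $b_n\to 0$, and $b_n\in\ell\Z_\ell$ for $n\geq2$, except that for $n=\ell=2$ we only get $b_2\in\Z_2$.

Let $f=\sum a_nq^n$ be a newform of weight $2$ on $\Gamma_0(p)$ with $L(f,1)\neq0$. The differential $\omega_f=f\,dq/q$ satisfies $w_p^*\omega_f=-\omega_f$, and the corresponding quotient $A_f$ of $J_0(p)$ has finitely many rational points, by Kolyvagin and Logachev \cite{KL}. The divisor $y+y^\sigma-w_p^{e_1}(\infty)-w_p^{e_2}(\infty)$ is defined over $\Q$, so its image in $A_f$ is torsion. Fix an embedding $\Qbar\subset\Qbar_\ell$ which induces $v$. Then the $\ell$-adic abelian integral of $\omega_f$ along this divisor vanishes. The points $z(t)$ lie in the residue disc of $\infty$, which is a smooth point of the reduction also for $\ell=p$, and on this disc we can integrate term by term. We obtain $\sum_n a_n(t_1^n+st_2^n)/n=0$, that is,
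\begin{equation}\label{eq:log}
\sum_{n\geq1}b_na_n=0.
\end{equation}

Consider the operator $\theta=\sum b_nT_n$ on $H\otimes\Z_\ell$. We have $\xi=(3-T_2)\{0,\infty\}$, so the $f$-isotypic component of $\xi$ is zero whenever $L(f,1)=0$. By \eqref{eq:log}, $\theta$ kills all the other components. Hence $\theta\xi=0$. If $\theta\equiv1\pmod\ell$, this gives $\xi=0$. Otherwise $\ell=2$ and $\theta\equiv1+T_2\pmod 2$. In both cases $(1+T_2)\xi\in2H$, contradicting Lemma \ref{lem:symbol}.
\end{proof}

\subsection{A modular unit}
As in \cite{BiluParent}, we exploit integrality by evaluating a modular unit. For an isogeny $\varphi\colon A\to A'$ of elliptic curves and a non-zero invariant differential $\omega'$ on $A'$, put
$$u(\varphi)=\frac{\Delta(A',\omega')}{\Delta(A,\varphi^*\omega')},$$
where $\Delta(A,\omega)$ is the discriminant of a Weierstrass equation with differential $\omega$. This number depends only on the isomorphism class of $\varphi$. It is multiplicative under composition, and $u(\varphi)u(\widehat\varphi)=n^{12}$ for $n=\deg\varphi$. If $\varphi$ is the cyclic $n$-isogeny represented by $\tau$, then $u(\varphi)=n^{12}\Delta(n\tau)/\Delta(\tau)$, and so
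\begin{equation}\label{eq:absu}
\log|u(\varphi)|=6\log n+h(j(A))-h(j(A')).
\end{equation}
If $\varphi$ is defined over $K$ and the curves are non-CM, then the formula $j=c_4^3/\Delta$ gives
\begin{equation}\label{eq:cube}
u(\varphi)\,j(A')/j(A)\in (K^\times)^3.
\end{equation}
Suppose that $j(A)$ is an algebraic integer. Over a field of good reduction, $\varphi$ pulls back a local N\'eron differential to an integral multiple of a local N\'eron differential. Hence $u(\varphi)$ is an algebraic integer, and the same argument for $\widehat\varphi$ shows that it divides $n^{12}$.

\begin{lemma}\label{lem:unit}
Let $x$ be an integral exceptional lift of level $N=ab$, where $\gcd(a,b)=1$. Then
$$u(\varphi_{1,a})=u(\varphi_{b,N}),\qquad \Nm u(\varphi_{1,a})=a^{12},\qquad h(j_1)+h(j_N)=h(j_a)+h(j_b).$$
\end{lemma}

\begin{proof}
The two factorizations of $\varphi_{1,N}$ give
$$\varepsilon:=\frac{u(\varphi_{1,a})}{u(\varphi_{b,N})}=\frac{u(\varphi_{1,b})}{u(\varphi_{a,N})}.$$
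The first quotient is a unit at the primes not dividing $a$, and the second at those not dividing $b$. So $\varepsilon$ is a unit. By \eqref{eq:conj} we have $\varepsilon=\Nm u(\varphi_{1,a})/a^{12}\in\Q$, hence $\varepsilon=\pm1$. If $K$ is imaginary, norms are positive and $\varepsilon=1$. If $K$ is real, then an isogeny of odd degree preserves the number of real $2$-torsion points, and hence the sign of the discriminant. As $a$ or $b$ is odd, we again get $\varepsilon=1$. The last equality now follows from \eqref{eq:absu}.
\end{proof}

\subsection{Comparison at infinity}
We now study the level sets of $h$. We use a reflection argument, of a type familiar from the study of hyperbolic metrics on plane domains; see for example \cite{Weitsman}. Put
$$\mu(z)=|z|^{-4/3}|z-1728|^{-1}.$$

\begin{lemma}\label{lem:reflect}
Let $\Pi\subset\CC$ be an open half-plane and let $z\mapsto z^*$ be the reflection in its boundary. Let $\Pi'$ be the set of $z\in\Pi$ with $z,z^*\notin\{0,1728\}$. If $\mu(z)>\mu(z^*)$ on $\Pi'$, then $h(z)\leq h(z^*)$ on $\Pi$, with strict inequality on $\Pi'$.
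\end{lemma}

\begin{proof}
As a function of $\tau$, the Laplacian of $h(j(\tau))$ is $6/(\im\tau)^2$. We also have the classical identity $|dj/d\tau|^6=(2\pi)^6|j|^4|j-1728|^3|\Delta|$. It follows that
$$\nabla^2h=\frac{3}{2\pi^2}\,\mu\, e^{h/3}\qquad\text{on }\CC\setminus\{0,1728\}.$$
Let $D(z)=h(z)-h(z^*)$. The hypothesis then gives
\begin{equation}\label{eq:subharm}
\nabla^2D(z)>0\qquad\text{for all } z\in\Pi' \text{ with } D(z)\geq0.
\end{equation}
The function $D$ vanishes on the boundary of $\Pi$. It also tends to $0$ at infinity, because $h(z)=\log|z|-6\log\log|z|+6\log(2\pi)+o(1)$. If $D$ were positive somewhere in $\Pi$, it would have a positive maximum at some $z_0\in\Pi$. By \eqref{eq:subharm}, $D$ would be subharmonic in a punctured neighbourhood of $z_0$, and so, being continuous, in a neighbourhood of $z_0$. By the maximum principle it would be constant there, contradicting \eqref{eq:subharm}. Thus $D\leq0$ on $\Pi$. A zero of $D$ in $\Pi'$ would be a local maximum, which \eqref{eq:subharm} also rules out.
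\end{proof}

\begin{proposition}\label{prop:arch}
Let $z,z'\in\CC\setminus\{0,1728\}$ satisfy $h(z)=h(z')$ and $z'\notin\{z,\bar z\}$. Then
$$0<\bigl|\,|z|^{2/3}-|z'|^{2/3}\bigr|<144.$$
\end{proposition}

\begin{proof}
Lemma \ref{lem:reflect} applies to the following half-planes.
\begin{itemize}
\item[(i)] Those which contain $1728$ and have $0$ on the boundary.
\item[(ii)] Those which contain both $0$ and $1728$.
\item[(iii)] The half-plane $\re w<864$, on which $\mu(w)/\mu(w^*)=(|w-1728|/|w|)^{1/3}>1$.
\end{itemize}
Put $r=|z|$ and $r'=|z'|$, and assume that $r\geq r'$. If $r=r'$, then the perpendicular bisector of $z$ and $z'$ passes through $0$. It is not the real axis, so it bounds a half-plane of type (i), and $h(z)\neq h(z')$. Hence $r>r'$.

The half-planes of type (i) also show that $h(|w|)\leq h(w)\leq h(-|w|)$ for all $w\in\CC$. If $r\geq r'+1728$, then using (iii) and (ii) for the two middle steps we get
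$$h(z')\leq h(-r')<h(r'+1728)\leq h(r)\leq h(z),$$
a contradiction. So $0<r^{2/3}-r'^{2/3}\leq(r-r')^{2/3}<1728^{2/3}=144$.
\end{proof}

\subsection{Comparison at $p$}
Let $\gamma_2=j^{1/3}\in q^{-1/3}(1+q\Z[[q]])$ be Weber's function, the quotient of the weight $4$ Eisenstein series by $\eta^8$. It satisfies $\gamma_2(-1/\tau)=\gamma_2(\tau)$. For $3\nmid n$, the usual criterion for eta quotients shows that $\gamma_2(n\tau)/\gamma_2(\tau)^n$ is a function on $X_0(n)$ defined over $\Q$. If $n\equiv1\pmod3$, the same is then true of $\gamma_2(n\tau)/\gamma_2(\tau)$.

We need the following form of the Kronecker congruence. The proof is the classical argument with $q$-expansions, as in \cite[Chapter 12]{Lang}.

\begin{lemma}\label{lem:kronecker}
Let $p\geq5$ be prime, let $\tau\in\HH$ be such that $j(\tau)$ is an algebraic integer, and let $\alpha$ be a twelfth root of $p^{12}\Delta(p\tau)/\Delta(\tau)$. Then, in the ring of algebraic integers,
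$$\gamma_2(p\tau)\equiv\gamma_2(\tau)^p\pmod\alpha,\qquad\gamma_2(\tau)\equiv\gamma_2(p\tau)^p\pmod{p/\alpha}.$$
\end{lemma}

\begin{proof}
The function
$$F(\tau)=\bigl(\gamma_2(p\tau)-\gamma_2(\tau)^p\bigr)^{12}\,\frac{\Delta(\tau)}{p^{12}\Delta(p\tau)}$$
is holomorphic on $\HH$ and invariant under $\Gamma_0(p)$. Its $q$-expansion has integer coefficients, since that of $\gamma_2(p\tau)-\gamma_2(\tau)^p$ is divisible by $p$. Moreover,
$$F(-1/\tau)=\bigl(\gamma_2(\tau/p)-\gamma_2(\tau)^p\bigr)^{12}\,\frac{\Delta(\tau)}{\Delta(\tau/p)}\in\Z((q^{1/p})).$$
So all the $\SL_2(\Z)$-translates of $F$ have expansions with algebraic integer coefficients, and $F$ is integral over $\Z[j]$. This proves the first congruence. The second follows on replacing $\tau$ by $-1/(p\tau)$.
\end{proof}

\section{Results}\label{sec:results}

We first rule out integral exceptional lifts in three situations, depending on the shape of $N$ and on the field $K$. We then reduce Theorem \ref{thm:large} to these situations. Finally, we treat the levels whose prime factors all lie in $\{2,3,5,7,13\}$.

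\subsection{The cases where $N$ has a small Hall divisor}

\begin{proposition}\label{prop:hall}
Let $x$ be an integral exceptional lift of level $N$, and suppose that $N$ has a proper Hall divisor $a\in\{2,3,4,5,7,9,13\}$. Then $a$ is odd and $K$ is real.
\end{proposition}

\begin{proof}
For these values of $a$, the number $A=a^{12/(a-1)}$ is an integer, and
$$t=A\,\bigl(\eta(a\tau)/\eta(\tau)\bigr)^{24/(a-1)}$$
generates the function field of $X_0(a)$ over $\Q$ and satisfies $t\circ w_a=A/t$. Let $y$ be the image of $x$ on $X_0(a)$. Then $t(y)^{a-1}=u(\varphi_{1,a})$, so Lemma \ref{lem:unit} gives $(\Nm t(y))^{a-1}=A^{a-1}$. If $a$ is even or $K$ is imaginary, it follows that $\Nm t(y)=A$. This means that $y^\sigma=w_a(y)$, contradicting Lemma \ref{lem:down}(a).
\end{proof}

\subsection{The case where $K$ is real}

\begin{proposition}\label{prop:real}
Suppose that $N$ is odd, is not a prime power, and has a prime factor $p\geq151$. Then there is no integral exceptional lift of level $N$ over a real quadratic field.
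\end{proposition}

\begin{proof}
Suppose that $x$ is such a lift. Write $N=ab$, where $a$ is a power of $p$ and $p\nmid b$; then $b>1$. For $d\mid N$ we have $E_d(\CC)=\CC/\Lambda_d$, where the lattices $\Lambda_d$ are stable under complex conjugation and the isogenies between the $E_d$ are induced by inclusions of lattices. Write
$$\Lambda_d\cap\R=\omega_d^+\Z,\qquad\Lambda_d\cap i\R=i\omega_d^-\Z,\qquad t_d=\log(\omega_d^-/\omega_d^+),$$
with $\omega_d^\pm>0$. The index $\kappa\in\{1,2\}$ of $\omega_d^+\Z+i\omega_d^-\Z$ in $\Lambda_d$ does not depend on $d$, because $N$ is odd. Put
$$\tau(t)=\frac{\kappa-1+ie^t}{\kappa},\qquad G(t)=h(j(\tau(t))).$$
Then $j_d=j(\tau(t_d))$. Multiplying a lattice by $i$ changes $t$ to $-t$, so $G$ is even.

The groups $\Lambda_a/\Lambda_1$ and $\Lambda_N/\Lambda_b$ are naturally isomorphic and cyclic of odd prime power order, so complex conjugation acts on both by the same sign. It follows that $t_a-t_1=t_N-t_b=\pm L$, where $L=\log a$. By Lemma \ref{lem:unit},
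$$G(t_a)-G(t_1)=G(t_N)-G(t_b).$$
We will show that $G(t+L)-G(t)$ is strictly increasing. This gives $t_1=t_b$, and hence $j_1=j_b$, which is a contradiction.

Let $Y=\im\tau(t)=e^t/\kappa$, so that $q=\pm e^{-2\pi Y}$. Logarithmic differentiation of $\Delta$ gives
$$G'(t)=2\pi YP-6,\qquad P=1-24\sum_{n\geq1}\sigma_1(n)q^n.$$
Using $\sigma_1(n)\leq n^2$, we find that $|P-1|<1.3$ for $Y\geq1/2$. For $Y\geq1$ we find that $|P-1|<0.05$ and
$$\frac{d(YP)}{dY}\geq1-48\pi\sum_{n\geq1}n^3e^{-2\pi n}>0.7.$$
Therefore the odd function $G'$ is strictly increasing on $[\log\kappa,\infty)$ and on $(-\infty,-\log\kappa]$, and $|G'|<21$ on the interval in between. In particular $G'(t)<21$ for $t\leq\log\kappa$. For $t\geq\log12$ we have $Y\geq 6$, and so $G'(t)>21$.

We have to prove that $G'(t+L)-G'(t)>0$. This expression is invariant under $t\mapsto-t-L$, so we may assume that $t+L\geq L/2$. As $a\geq151>12^2$, we then have $t+L>\log12$. If $t\geq\log\kappa$, the claim follows from monotonicity. Otherwise $G'(t)<21<G'(t+L)$.
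\end{proof}

\subsection{The case where $K$ is imaginary}
This is the central case. Its starting point, that a quotient of norms of $j$-invariants is a cube, is in the spirit of the results of Gonz\'alez \cite{Gonzalez} on such norms.

\begin{proposition}\label{prop:imag}
Let $N=pM$, where $p\geq151$ is prime, $M>1$ and $p\nmid M$. Suppose that $p\equiv2\pmod3$ or $M\equiv1\pmod3$. Then there is no integral exceptional lift of level $N$ over an imaginary quadratic field.
\end{proposition}

\begin{proof}
Suppose that $x$ is such a lift. We have $j_N=\bar j_1$ and $j_M=\bar j_p$, so Lemma \ref{lem:unit} gives $h(j_1)=h(j_p)$. Consider the positive real algebraic integers
$$c=|j_1|^{2/3}=(j_1j_N)^{1/3},\qquad c'=|j_p|^{2/3}=(j_pj_M)^{1/3}.$$
Since $j_p\notin\{j_1,j_N\}$, Proposition \ref{prop:arch} shows that
\begin{equation}\label{eq:144}
0<|c-c'|<144.
\end{equation}
We take norms in \eqref{eq:cube} for $\varphi_{1,p}$, and use $\Nm u(\varphi_{1,p})=p^{12}$. This shows that $R=c'/c$ is rational. Therefore $(c-c')^3=c^3(1-R)^3$ lies in $\Z$. Let $v$ be a valuation of $\Qbar$ with $v(p)=1$. We will prove that
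\begin{equation}\label{eq:goal}
v(c-c')\geq1.
\end{equation}
Then $p^3$ divides $(c-c')^3$, which contradicts \eqref{eq:144}.

Let $\tau\in\HH$ represent $x$, and put $g_d=\gamma_2(d\tau)$, so that $g_d^3=j_d$. By Lemma \ref{lem:unit} there is an $\alpha$ with $\alpha^{12}=u(\varphi_{1,p})=u(\varphi_{M,N})$, and $0\leq v(\alpha)\leq1$. Lemma \ref{lem:kronecker}, applied to $\tau$ and to $M\tau$, gives
\begin{align}
g_p&\equiv g_1^p, & g_N&\equiv g_M^p &&\pmod\alpha,\label{eq:k1}\\
g_1&\equiv g_p^p, & g_M&\equiv g_N^p &&\pmod{p/\alpha}.\label{eq:k2}
\end{align}
From now on, all congruences are modulo the maximal ideal of $v$. At least one of \eqref{eq:k1} and \eqref{eq:k2} holds modulo this ideal. The residue field of $K$ is contained in $\F_{p^2}$, on which the $p$-th power map is an involution. So in either case
\begin{equation}\label{eq:kj}
j_p\equiv j_1^p,\qquad j_M\equiv j_N^p.
\end{equation}
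In particular, in each of the pairs $(j_1,j_p)$ and $(j_M,j_N)$, either both entries are units at $v$ or neither is. There are three possibilities.

\smallskip
\emph{Both pairs consist of units.} By \eqref{eq:kj} we have $c'^3\equiv(c^3)^p\equiv c^3$, since $c^3\in\Z$. Thus $R^3\equiv1$. It is enough to show that $R\equiv1$, as then $v(1-R)\geq1$ because $R$ is rational. This is clear if $p\equiv2\pmod3$.

Otherwise $p\equiv M\equiv1\pmod3$. Then $g_p/g_1$, $g_1/g_M$ and $g_N/g_p$ are the values at $x$ of functions on $X_0(N)$ defined over $\Q$, so they lie in $K$. The point $x^\sigma=w_N(x)$ is represented by $-1/(N\tau)$, so $(g_p/g_1)^\sigma=g_M/g_N$. Hence $g_pg_M/(g_1g_N)$ is a rational number with the same cube as $R$, and
$$R=\frac{g_pg_M}{g_1g_N}.$$
Now \eqref{eq:k1} gives $R\equiv(g_1/g_M)^{p-1}$ if $v(\alpha)>0$, and \eqref{eq:k2} gives $R\equiv(g_N/g_p)^{p-1}$ if $v(\alpha)=0$. In both cases the reduction of $R$ is a $(p-1)$-th power in $\F_{p^2}^\times$, so $R^{p+1}\equiv1$. As $R^3\equiv1$ and $3\nmid p+1$, we get $R\equiv1$.

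\smallskip
\emph{Exactly one pair consists of units.} Then $v(j_1)\neq v(j_N)$, so $p$ splits in $K$ and $v(K^\times)=\Z$. The numbers $u(\varphi_{1,M})$ and $u(\varphi_{p,N})$ divide $M^{12}$, so they are units at $v$. By \eqref{eq:cube}, both $v(j_1)-v(j_M)$ and $v(j_p)-v(j_N)$ are divisible by $3$. So the two non-units have valuation at least $3$. Each of the products $j_1j_N$ and $j_pj_M$ contains one of them. Hence $v(c)\geq1$ and $v(c')\geq1$.

\smallskip
\emph{Neither pair consists of units.} For $d\in\{1,p,M,N\}$ we then have $v(j_d)\geq1/2$, and so $v(g_d^p)\geq p/6>1$. From \eqref{eq:k1} and \eqref{eq:k2} we obtain
$$v(g_p),\,v(g_N)\geq v(\alpha),\qquad v(g_1),\,v(g_M)\geq1-v(\alpha).$$
Hence $v(c)=v(g_1g_N)\geq1$ and $v(c')=v(g_pg_M)\geq1$.

\smallskip
This proves \eqref{eq:goal} in all cases.
\end{proof}

\subsection{The levels with a prime factor $p=11$ or $p\geq17$}

\begin{proof}[Proof of Theorem \ref{thm:large}]
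Let $N$ be the smallest counterexample. As $N\notin\cE$, there is an exceptional lift $x$ of level $N$. Call a prime \emph{small} if it lies in $\{2,3,5,7,13\}$, and \emph{large} if it is at least $151$. By Theorem \ref{thm:known}(a) and (c), every prime factor of $N$ is small or large, at least one is large, and $N$ is not a prime power. If $\ell^2\mid N$ for a prime $\ell$, then by Lemma \ref{lem:down}(b) and the minimality of $N$, the integer $N/\ell^2$ is prime or has no large prime factor. So $N$ has one of the following forms:
\begin{itemize}
\item[(A)] $N$ is squarefree;
\item[(B)] $N=p\ell^2$, where $p$ is a large prime and $\ell\neq p$ is prime;
\item[(C)] $N=sp^2$, where $p$ is a large prime and $s>1$ is a product of distinct small primes.
\end{itemize}
In particular $N$ is not a square, so $x$ is integral by Proposition \ref{prop:integral}.

If $N$ is even, then $2$ or $4$ is a Hall divisor of $N$, which is impossible by Proposition \ref{prop:hall}. So $N$ is odd, and $K$ is imaginary by Proposition \ref{prop:real}. Proposition \ref{prop:hall} now excludes case (C), case (B) with $\ell=3$, and case (A) when $N$ has a small prime factor.

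In case (B) with $\ell\neq3$, we apply Proposition \ref{prop:imag} with $M=\ell^2\equiv1\pmod3$. It remains to consider a product $N$ of distinct large primes. If one of them is $2$ modulo $3$, we take it as $p$ in Proposition \ref{prop:imag}. If not, we take any of them as $p$, and then $M\equiv1\pmod3$. In each case we reach a contradiction.
\end{proof}

\subsection{The cases $N=28,30,40,45$ and $48$}
For these levels $X_0^+(N)$ has genus $1$. We identify it with the help of the Shimura subgroup (see \cite{LingOesterle}) and then count points. The data are in Table \ref{tab:genus1}.

\begin{proposition}\label{prop:genus1}
For $N\in\{28,30,40,45,48\}$, the curve $X=X_0^+(N)$ has no exceptional points.
\end{proposition}

\begin{proof}
Write $N=nr$, with $n$ as in Table \ref{tab:genus1}. Then $r$ is prime, and $J_0(n)$ is an elliptic curve on which $w_n$ acts as $-1$. Let $a_r$ be the $r$-th coefficient of the newform of level $n$. Let $\pi_1,\pi_r\colon X_0(N)\to X_0(n)$ be the maps induced by $\tau\mapsto\tau$ and $\tau\mapsto r\tau$, and put $\phi=\pi_1^*-\pi_r^*\colon J_0(n)\to J_0(N)$. As $\pi_1w_N=w_n\pi_r$, the image of $\phi$ is fixed by $w_N$. The double cover $\rho\colon X_0(N)\to X$ is ramified, so $\rho^*$ is injective, and $\phi=\rho^*\psi$ for a homomorphism $\psi\colon J_0(n)\to\Jac(X)$ defined over $\Q$. Composing $\phi$ with its dual gives
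$$2\deg\psi=(\pi_{1*}-\pi_{r*})(\pi_1^*-\pi_r^*)=2(\deg\pi_1-a_r).$$

The curve $Y$ in the table is the modular curve of $\Gamma_1(n)$ for $n=14,15$, and of $\Gamma_0(n)\cap\Gamma_1(n/2)$ for $n=20,24$. It has genus $1$, and in each row the degree of $Y\to X_0(n)$ equals $\deg\pi_1-a_r$. Let $\Sigma$ be the kernel of the isogeny $J_0(n)\to\Jac(Y)$. Its points correspond to characters of $\Gamma_0(n)$ which depend only on the lower right entry. This entry is unchanged under conjugation by $\operatorname{diag}(r,1)$, so $\pi_1^*$ and $\pi_r^*$ agree on $\Sigma$. Comparing orders, we get $\ker\psi=\Sigma$. As $X$ and $Y$ have rational cusps, it follows that $X\simeq Y$ over $\Q$. The Mordell--Weil groups of the four elliptic curves $Y$ are classical and consist of cusps (see \cite{Mazur77}). They have order $6$ for $X_1(14)$ and $X_1(2,10)$, and order $4$ for $X_1(15)$ and $X_1(2,12)$.

It remains to exhibit this many rational cusps and CM points on $X$. For the five levels, $X_0(N)$ has $6,8,8,4$ and $8$ rational cusps respectively, and $w_N$ permutes them freely. Let $\OO$ be an imaginary quadratic order of class number one with $\OO^\times=\{\pm1\}$, and let $A/\Q$ have CM by $\OO$. If $\beta\in\OO$ has norm $N$ and is not divisible in $\OO$ by an integer greater than $1$, then $(A,\ker\beta)$ is a point on $X_0(N)$. Its Galois conjugate and its image under $w_N$ are both $(A,\ker\bar\beta)$. So it gives a rational point on $X$, which determines $\OO$, and determines $\beta$ up to sign and conjugation. The cusps and the elements $\beta$ listed in Table \ref{tab:genus1} therefore account for all of $X(\Q)$.
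\end{proof}

\subsection{The remaining levels}
For the other levels we go down to curves whose quadratic points are known. All the non-cuspidal quadratic points on $X_0(n)$ are CM points for the following $n$:
\begin{equation}\label{eq:cmlist}
42,\ 56,\ 60,\ 63,\ 64,\ 72,\ 75,\ 80,\ 90,\ 96,\ 100,\ 169.
\end{equation}
See \cite{OzmanSiksek} for $n=42,56,63,64,72,75$, \cite{NajmanVukorepa} for $n=60$, \cite{AKMNOV} for $n=80,100$, \cite{NajmanNovak} for $n=90,96$ and \cite{BNP} for $n=169$. For $n=65$, $91$ and $125$, every non-cuspidal non-CM quadratic point $y$ on $X_0(n)$ satisfies $y^\sigma=w_n(y)$; see \cite{Box}, \cite{Vukorepa} and \cite{BNP} respectively.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $X_0^+(N)$ has genus $0$, it has infinitely many rational points, since it has a rational cusp. So does $X_0^+(65)$, which is an elliptic curve of rank $1$. Only finitely many of these points are cusps or CM points. For $N=91$ and $125$, exceptional points are given in \cite{Galbraith}.

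Conversely, let $N\notin\cE$ be composite, and suppose that there is an exceptional lift of level $N$. By Theorem \ref{thm:large}, all the prime factors of $N$ lie in $\{2,3,5,7,13\}$. By Theorem \ref{thm:known}(b), $N$ is not divisible by $26,27,35,98$ or $343$. It is not divisible by any $n$ in \eqref{eq:cmlist}, since the lift would give a non-CM quadratic point on $X_0(n)$. By Lemma \ref{lem:down}(a), it is not divisible by $65$, $91$ or $125$. We list the possibilities according to the largest prime factor of $N$.
\begin{itemize}
\item If it is $13$, then $N/13$ divides $9$, so $N\in\{39,117\}$.
\item If it is $7$, then $5\nmid N$. For even $N$, the excluded divisors $42,56,98$ leave $N\in\{14,28\}$. For odd $N$, the excluded divisors $63,343$ leave $N\in\{21,49,147\}$.
\item If it is $5$ and $25\mid N$, the excluded divisors $75,100,125$ leave $N\in\{25,50\}$. If $25\nmid N$, the excluded divisors $27,60,80,90$ leave $N\in\{10,15,20,30,40,45\}$.
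\item If it is $2$ or $3$, the excluded divisors $27,64,72,96$ leave the divisors of $32$, $36$ and $48$.
\end{itemize}
The composite values outside $\cE$ are $28,30,40,45,48,117$ and $147$. The first five are ruled out by Proposition \ref{prop:genus1}. For the last two, $X_0^+(N)$ has genus $4$, and Theorem \ref{thm:known}(d) applies.
\end{proof}

We end with a consequence for $\Q$-curves having an additional isogeny.

\begin{corollary}
Let $E$ be a non-CM $\Q$-curve of degree $d\notin\{1,2,3,4,5,9\}$ over a quadratic field $K$. If $E$ has a cyclic isogeny over $K$ of degree $m$ prime to $d$, then $E$ comes from a rational point on $X_0(dm)/w_d$.
\end{corollary}

\begin{proof}
By \cite[Proposition 3.1]{NajmanNovak}, there is a $k\mid m$ such that $E$ comes from a rational point on $X_0(dm/k)/w_d$ and an isogenous curve comes from a rational point on $X_0^+(k^2d)$. If $k>1$, then $k^2d\in\cE$ by Theorem \ref{thm:main}. As $\gcd(k,d)=1$, this forces $d\in\{1,2,3,4,5,9\}$.
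\end{proof}

\section{Tables}\label{sec:tables}

Table \ref{tab:main} summarizes the classification. The numbers of exceptional points for $N=91$ and $125$ are taken from \cite[Theorem 1.3]{ArulMuller}. Table \ref{tab:genus1} contains the data for Proposition \ref{prop:genus1}. There, ``degree'' is the degree of $Y\to X_0(n)$, ``cusps'' is the number of rational cusps on $X_0^+(N)$, and each $\beta$ is preceded by the discriminant of its order $\OO$.

\begin{table}[H]
\caption{The composite $N$ for which $X_0^+(N)$ has exceptional points}\label{tab:main}
{\small
\begin{tabular}{lcc}
\toprule
$N$ & genus & exceptional points\\
\midrule
$4,6,8,9,10,12,14,15,16,18,20,$ & $0$ & infinitely many\\
$21,24,25,26,27,32,35,36,39,49,50$ & & \\[0.5ex]
$65$ & $1$ & infinitely many\\[0.5ex]
$91$ & $2$ & $2$, with $K=\Q(\sqrt{-87})$\\[0.5ex]
$125$ & $2$ & $1$, with $K=\Q(\sqrt{509})$\\
\bottomrule
\end{tabular}}
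\end{table}

\begin{table}[H]
\caption{The rational points on $X_0^+(N)$ for $N=28,30,40,45,48$}\label{tab:genus1}
{\small
\begin{tabular}{cccccccrl}
\toprule
$N$ & $n$ & $a_r$ & $Y$ & degree & $\#Y(\Q)$ & cusps & CM & $\beta$\\
\midrule
$28$ & $14$ & $-1$ & $X_1(14)$ & $3$ & $6$ & $3$ & $-7$ & $(7+3\sqrt{-7})/2$\\
 & & & & & & & $-12$ & $5+\sqrt{-3}$\\
 & & & & & & & $-12$ & $1+3\sqrt{-3}$\\[0.5ex]
$30$ & $15$ & $-1$ & $X_1(15)$ & $4$ & $4$ & $4$ & & \\[0.5ex]
$40$ & $20$ & $0$ & $X_1(2,10)$ & $2$ & $6$ & $4$ & $-16$ & $6+2i$\\
 & & & & & & & $-16$ & $2+6i$\\[0.5ex]
$45$ & $15$ & $-1$ & $X_1(15)$ & $4$ & $4$ & $2$ & $-11$ & $(13+\sqrt{-11})/2$\\
 & & & & & & & $-11$ & $1+2\sqrt{-11}$\\[0.5ex]
$48$ & $24$ & $0$ & $X_1(2,12)$ & $2$ & $4$ & $4$ & & \\
\bottomrule
\end{tabular}}
\end{table}

\end{document}
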